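\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3.2cm,vmargin=3.3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\V}{\mathbb V}
\newcommand{\Mb}{\overline M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\J}{\mathsf J}
\newcommand{\jj}{\mathbf j}

\title{New motives on moduli spaces of curves appear in the middle degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\V_\lambda$ be a symplectic local system on the moduli space $M_g$ of curves of genus $g\geq 3$. We prove that, for all but finitely many $\lambda$, every Galois representation occurring in its cohomology outside the middle degree $3g-3$ comes from lower genus or from a local system of smaller highest weight. Modulo these earlier terms, the motivic Euler characteristic of $\V_\lambda$ is thus $(-1)^{g-1}$ times a pure representation of weight $3g-3+|\lambda|$, as in the Eichler--Shimura theorem. The proof uses a mixed hard Lefschetz theorem for the Johnson class. We also prove a version without exceptional weights for partitions with many rows.
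\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivic Euler characteristics of local systems}
Fix $g\geq 3$ and put $d=3g-3$. Let $\pi\colon C_g\to M_g$ be the universal curve and $\V=R^1\pi_*\Q$. A partition $\lambda=(\lambda_1\geq\dots\geq\lambda_g\geq0)$ determines an irreducible summand $\V_\lambda$ of $\V^{\otimes|\lambda|}$. We write $l(\lambda)$ for the number of nonzero parts and $\|\lambda\|=(\sum\lambda_i^2)^{1/2}$. After tensoring with $\Q_\ell$, all cohomology groups are representations of $\mathrm{Gal}(\overline\Q/\Q)$. The classes
\[
\chi_c(M_g,\V_\lambda)=\sum_j(-1)^j[H^j_c(M_g,\V_\lambda)]
\]
carry the same information as the $S_n$-equivariant motivic Euler characteristics of the spaces $M_{g,n}$. The latter are polynomials in the Tate class $\mathsf L$ exactly when $3g+2n<25$ \cite{CLPW,PW}. After the work of Bergstr\"om, Canning, Petersen, and Schmitt \cite{BCPS}, all but six of these polynomials are known. Our subject is the structure of the answer outside the polynomial range.

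The \emph{inner cohomology} $H^j_!(M_g,\V_\lambda)$ is the image of $H^j_c$ in $H^j$. It is pure of weight $j+|\lambda|$. We call an irreducible Galois representation \emph{of lower genus} if one of its Tate twists is a constituent of the cohomology of a product $\prod\Mb_{g_i,n_i}$ with all $g_i<g$ and $\sum g_i\leq g$. Everything in $H^j_c$ apart from the inner cohomology is of lower genus (Lemma~\ref{lem:boundary}), so the question is in which degrees the inner cohomology contains something new.

In genus $1$, the Eichler--Shimura theorem places the motives of cusp forms in the middle degree. On the moduli space $A_g$ of abelian varieties, inner cohomology with regular coefficients lies in the middle degree \cite{Fa}. This underlies the calculations in genus $2$ and $3$ in \cite{Pe,BFG}. These results use automorphic methods, which do not apply to $M_g$ in general. The only constraint we know of for all $g$ and $\lambda$ is Harer's theorem that the mapping class group has virtual cohomological dimension $4g-5$ \cite{Har}. It gives $H^j_c(M_g,\V_\lambda)=0$ for $j<2g-1$, and leaves the $2g-3$ degrees with $|j-d|\leq g-2$ for the inner cohomology.

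\subsection{Results}
We show that, with finitely many exceptions, only one of these degrees contributes new representations.

\begin{thm}\label{thm:main}
For each $g\geq3$, the following holds for all but finitely many $\lambda$. If $j<d$, then $H^j_!(M_g,\V_\lambda)$ is a subquotient of a direct sum of Tate twists of the representations $H^d_c(M_g,\V_\mu)$ with $\|\mu\|<\|\lambda\|$.
\end{thm}

The subquotient is realized by explicit maps, given in Theorem~\ref{thm:johnson}. Poincar\'e duality takes care of the degrees $j>d$.

\begin{cor}\label{cor:euler}
For each $g\geq 3$ and all but finitely many $\lambda$,
\[
\chi_c(M_g,\V_\lambda)=(-1)^{g-1}[H^d_!(M_g,\V_\lambda)]+R_\lambda,
\]
where $R_\lambda$ is a $\Z[\mathsf L^{\pm1}]$-linear combination of representations of lower genus and of constituents of the $H^d_!(M_g,\V_\mu)$ with $\|\mu\|<\|\lambda\|$.
\end{cor}

In terms of point counts, the sum over $M_g(\mathbf F_q)$ of the traces of Frobenius on $\V_\lambda$ has square root cancellation, up to terms coming from lower genus or from smaller weights.

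It is also natural to order the local systems by the number $|\lambda|$ of marked points. For this order we have a statement with no exceptional weights.

\begin{thm}\label{thm:rows}
Let $j<d$. Suppose that $l(\lambda)\geq g-1$, or that $j<2g-3+l(\lambda)$. Then $H^j_!(M_g,\V_\lambda)$ is a subquotient of a direct sum of Tate twists of the representations $H^\bullet_c(M_g,\V_\mu)$ with $|\mu|<|\lambda|$.
\end{thm}

In particular, Theorem~\ref{thm:rows} covers all degrees below the middle for every regular weight. For $l(\lambda)\geq3$ it shortens the interval of degrees left open by Harer's theorem.

\subsection{Methods}
Cup product with the Johnson class in $H^1(M_g,\V_{111})$ relates the cohomology of neighboring local systems. The class $\kappa_1$ is a quadratic expression in the Johnson class, and it satisfies hard Lefschetz on $L^2$-cohomology. So an inner class below the middle degree survives some of these cup products. The difficulty is to show that it survives one that \emph{lowers} the highest weight.

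To do this we treat all the $\V_\lambda$ at once, using the local system of regular functions on the symplectic frame bundle. We show that its $L^2$-cohomology satisfies hard Lefschetz for a cone of quadratic expressions in the Johnson class, which need not be invariant under $\mathrm{Sp}_{2g}$. A relation in the cohomology of the universal curve supplies an element of this cone that involves only weights far from orthogonal to $\lambda$. If all the lowering maps vanished on a class, this element would almost annihilate the corresponding highest weight vector, which is impossible for large $\lambda$.

The quadratic relations satisfied by the Johnson class are known from the work of Morita, Kawazumi--Morita, and Garoufalidis--Nakamura; see \cite{KM,GN,PTY}. We derive the consequence that we need. Our Lefschetz theorem is modelled on the mixed hard Lefschetz theorem \cite{DN}. Theorem~\ref{thm:rows} uses instead the vanishing of the $(g+1)$st power of the theta class, much as in the proof of the vanishing of tautological classes by Clader, Grushevsky, Janda, and Zakharov \cite{CGJZ}. The cuspidal classes used there are dual to the classes modulo pullbacks and $\psi$-multiples studied in \cite{CLP}.

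\subsection{Beyond Theorems \ref{thm:main} and \ref{thm:rows}}
We do not prove that the inner cohomology outside the middle degree vanishes, and we do not estimate how much of the middle cohomology is new. The proof gives no practical bound for the exceptional set in Theorem~\ref{thm:main}. Neither theorem says anything about the trivial local system, and neither determines the six polynomials left open in \cite{BCPS}.

\section{Inner cohomology and Johnson maps}
Here we reduce Theorem~\ref{thm:main} to a statement about singular cohomology.

\subsection{Fibered powers}\label{sec:powers}
Let $\pi^n\colon C_g^n\to M_g$ be the $n$th fibered power of the universal curve. Let $K$ be the relative canonical class, $\kappa=\kappa_1=\pi_*K^2$, and $m=2g-2$. The class $o=K/m-\kappa/(2m^2)$ satisfies
\begin{equation}\label{eq:o}
\pi_*o=1,\qquad \pi_*(o^2)=0,\qquad K=m\,o+\frac{\kappa}{2m}.
\end{equation}
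On $C_g^n$ we put $\gamma_{ij}=\Delta_{ij}-o_i-o_j$, where $\Delta_{ij}$ is the diagonal and $\Delta_{ii}=-K_i$. The correspondences $o_1,\gamma_{12},o_2$ are orthogonal projectors, which split $R\pi_*\Q$ as $\Q\oplus\V[-1]\oplus\Q(-1)[-2]$; see \cite{PTY}. The K\"unneth formula and the Koszul sign rule give two facts.
\begin{enumerate}
\item[(i)] If $n=|\lambda|$ and $a\leq l(\lambda)$, then $\V_\lambda[-n]$ is a direct summand of $(R\pi^n_*\Q)^{S_a}$.
\item[(ii)] $H^\bullet_c(C_g^n)$ is a direct sum of Tate twists of groups $H^\bullet_c(M_g,\V_\mu)$ with $|\mu|\leq n$.
\end{enumerate}

\begin{lem}\label{lem:boundary}
All constituents of the kernel of $H^j_c(M_g,\V_\lambda)\to H^j(M_g,\V_\lambda)$ are of lower genus.
\end{lem}

\begin{proof}
Let $n=|\lambda|$, and let $U\subset\Mb_{g,n}$ be the locus of curves with rational tails. It maps properly and birationally to $C_g^n$. By (i), our map is a direct summand of $H^{j+n}_c(U)\to H^{j+n}(U)$. The complement of $U$ is a normal crossings divisor, so every constituent of the kernel is a Tate twist of a constituent of the cohomology of one of its normalized closed strata. All vertices of the corresponding stable graphs have genus less than $g$.
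\end{proof}

\subsection{Johnson maps}
We use the following theorem, which rests on Johnson's computation of the abelianization of the Torelli group.

\begin{thm}[Hain \cite{Hain}]\label{thm:hain}
We have $H^1(M_g,\V_\lambda)=0$ for $\lambda\neq(1,1,1)$, and $H^1(M_g,\V_{111})\cong\Q(-2)$. The latter is spanned by the class of the normal function of the Ceresa cycle.
\end{thm}

We call this generator the \emph{Johnson class}. A \emph{Johnson map} is a map
\[
H^j_c(M_g,\V_\lambda)\longrightarrow H^{j+1}_c(M_g,\V_\mu)
\]
given by cup product with the Johnson class, followed by a morphism $\V_{111}\otimes\V_\lambda\to\V_\mu$. It is Galois equivariant up to a Tate twist. If it is nonzero, then $\mu-\lambda$ is a weight of the representation $V_{111}$, so $\|\mu-\lambda\|\leq\sqrt3$. We call it \emph{lowering} if $\|\mu\|<\|\lambda\|$.

\begin{thm}\label{thm:johnson}
Suppose that $\|\lambda\|$ is sufficiently large in terms of $g$, and let $j<d$. If $x\in H^j_c(M_g,\V_\lambda)$ is killed by every composite of $d-j$ lowering Johnson maps, then $x$ maps to zero in $H^j(M_g,\V_\lambda)$.
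\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:euler}, assuming Theorem \ref{thm:johnson}]
Let $F$ be the direct sum of a finite set of these composites that spans all of them. Then $H^j_!(M_g,\V_\lambda)$ is a quotient of the image of $F$, which proves Theorem~\ref{thm:main}.

By Lemma~\ref{lem:boundary}, for $j<d$ each constituent of $H^j_!(M_g,\V_\lambda)$ is therefore of lower genus, or a twist of a constituent of some $H^d_!(M_g,\V_\mu)$ with $\|\mu\|<\|\lambda\|$. By Poincar\'e duality, this class of representations is closed under duals, and $H^{2d-j}_!$ is dual to $H^j_!$ up to a twist. So the same holds for $j>d$. A second application of Lemma~\ref{lem:boundary} gives the corollary.
\end{proof}

\section{$L^2$-cohomology}
From now on we work over $\C$. Our orbifolds are quotients of manifolds by finite groups, so analytic statements about them follow from the case of manifolds by taking invariants.

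\subsection{Harmonic forms}
Let $X$ be a complex orbifold of dimension $r$ with a complete K\"ahler form $\omega$. Let $\mathbb E$ be a polarized variation of Hodge structure, with its Hodge metric. Write $\cH^\bullet(\mathbb E)$ for the space of square integrable harmonic $\mathbb E$-valued forms, and $\Pi$ for the orthogonal projection onto it. Let $L$ be multiplication by $\omega$ and $\Lambda$ its adjoint.

\begin{lem}\label{lem:L2}
\begin{enumerate}
\item $L$ and $\Lambda$ preserve $\cH^\bullet(\mathbb E)$, and $[L,\Lambda]=j-r$ in degree $j$. In particular, $L^k$ is injective on $\cH^j(\mathbb E)$ for $k\leq r-j$.
\item If $\alpha$ is a bounded closed form with values in $\mathrm{Hom}(\mathbb E,\mathbb E')$, and $x$ is closed and square integrable, then $\Pi(\alpha\wedge x)=\Pi(\alpha\wedge\Pi x)$.
\item $\Pi$ induces a map $H^j_c(X,\mathbb E)\to\cH^j(\mathbb E)$, whose kernel maps to zero in $H^j(X,\mathbb E)$.
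\end{enumerate}
\end{lem}

\begin{proof}
The Laplacian commutes with $L$ and $\Lambda$ by Deligne's K\"ahler identities \cite[\S2]{Zu}, which gives (1). As the metric is complete, the space of closed $L^2$-forms is the orthogonal sum of $\cH^\bullet(\mathbb E)$ and the closure of the space of differentials of compactly supported forms; see \cite[\S1.1]{Gr}. Multiplication by $\alpha$ respects the second summand, which gives (2). An element of that summand pairs to zero with every closed compactly supported form, so (3) follows from Poincar\'e duality.
\end{proof}

\begin{lem}\label{lem:metrics}
The class $\kappa$ on $M_g$, and the classes $\sum t_iK_i$ on $C_g^n$ with all $t_i>0$, are represented by complete K\"ahler forms.
\end{lem}

\begin{proof}
The Weil--Petersson form represents a positive multiple of $\kappa$ \cite{Wo}, and McMullen's complete K\"ahler form differs from it by an exact form \cite{Mc}. Next, put $\eta=K+2o$, so that $K=\frac m{2g}\eta+\frac1{2gm}\kappa$. The class $\eta$ is a positive multiple of the pullback of the theta class of the universal Jacobian along $p\mapsto mp-K$. The flat theta form is semipositive, and its pullback is positive on the fibers of $\pi$. Hence $\sum t_iK_i$ is represented by the sum of a semipositive form, positive on the fibers of $\pi^n$, and the pullback of a complete K\"ahler form. This sum is K\"ahler, and it is complete because $\pi^n$ is proper.
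\end{proof}

\subsection{Deforming a Lefschetz operator}\label{sec:deform}
Let $\cH=\bigoplus_{j=0}^{2d}\cH^j$ be a graded Hilbert space, and let $H$ act by $j-d$ on $\cH^j$. Let $E$ be a complex vector space with an antilinear map $\jj$ such that $\jj^2=-1$. Suppose we are given bounded, pairwise anticommuting operators $\J(\xi)$ of degree $1$, depending linearly on $\xi\in E$. We call a bounded operator $L$ of degree $2$ \emph{K\"ahler} if it commutes with all $\J(\xi)$, and if for some equivalent inner product making the grading orthogonal we have
\begin{equation}\label{eq:kahler}
[L,L^*]=H,\qquad \J(\xi)^*=[\J(\jj\xi),L^*]\quad\text{for all }\xi\in E.
\end{equation}
The first identity gives $\|Lv\|^2\geq(d-j)\|v\|^2$ on $\cH^j$ for that inner product. So a K\"ahler operator is bounded below in degrees $j<d$, also for the original norm.

\begin{prop}\label{prop:deform}
If $L$ is K\"ahler and $\xi\in E$, then $L+\J(\xi)\J(\jj\xi)$ is K\"ahler.
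\end{prop}

\begin{proof}
We conjugate $L$ into the new operator. Put $\Lambda=L^*$, $A=\J(\xi)$, $B=\J(\jj\xi)$, and $N=AB$. Then $A^*=[B,\Lambda]$ and $B^*=-[A,\Lambda]$. Write $\{\ ,\ \}$ for the anticommutator. Taking the commutator of $\Lambda$ with the relations $A^2=B^2=\{A,B\}=0$ gives
\[
\{A,B^*\}=\{B,A^*\}=0,\qquad \{A,A^*\}=\{B,B^*\}=:D\geq0.
\]
Hence $D$ commutes with $A$, $B$, and their adjoints. Since $[L,A^*]=[B,H]=-B$, we get $[L,D]=-\{A,B\}=0$. So $D$ also commutes with $L$ and $\Lambda$.

Let $X=[N,\Lambda]=AA^*-B^*B$. Then $[X,A]=DA$ and $[X,B]=DB$, and therefore
\[
[X,N]=2DN,\qquad [X,L]=[N,[\Lambda,L]]=2N.
\]
Put $Y=f(D)X$, where $f(s)=\log(1+s)/(2s)$. This operator is bounded, self-adjoint, and of degree $0$. We have $[Y,L]=2f(D)N$ and $[Y,N]=\log(1+D)N$. Summing the exponential series gives
\[
L':=e^YLe^{-Y}=L+N.
\]
For the inner product $\langle e^{-Y}x,e^{-Y}y\rangle$, the adjoint of an operator $P$ is $e^{2Y}P^*e^{-2Y}$. The adjoint of $L'$ is thus $\Lambda'=e^Y\Lambda e^{-Y}$, and $[L',\Lambda']=H$.

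It remains to check the second identity of \eqref{eq:kahler}. The $\mathfrak{sl}_2$-triple $(L,H,\Lambda)$ acts on bounded operators by commutators, with finitely many weights. Let $w=e^Le^{-\Lambda}e^L$ be its Weyl element. An operator $P$ of degree $1$ commuting with $L$ is a highest weight vector of weight $1$, so $wPw^{-1}=[P,\Lambda]$. Similarly, $N$ is a highest weight vector of weight $2$, so $wXw^{-1}=-X$, and hence $wYw^{-1}=-Y$. The Weyl element of $(L',H,\Lambda')$ is therefore $w'=e^Ywe^{-Y}=e^{2Y}w$. For $\zeta\in E$, the new adjoint of $\J(\zeta)$ is
\[
e^{2Y}w\,\J(\jj\zeta)\,w^{-1}e^{-2Y}=w'\J(\jj\zeta)w'^{-1}=[\J(\jj\zeta),\Lambda'],
\]
where the last step uses that $\J(\jj\zeta)$ commutes with $L'$.
\end{proof}

\section{The Johnson class}
In this section we prove Theorem~\ref{thm:johnson}.

\subsection{Frames}
Let $V=\C^{2g}$, with symplectic form $\langle\ ,\ \rangle$ and symplectic basis $\mathcal E=\{a_1,b_1,\dots,a_g,b_g\}$, which we declare to be orthonormal. Put $G=\mathrm{Sp}(V)$. Let $\jj$ be the antilinear map with $\jj a_i=b_i$ and $\jj b_i=-a_i$, extended to $\bigwedge^\bullet V$.

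A \emph{frame} of a curve $C$ is a symplectic isomorphism $\phi\colon V\to H^1(C,\C)$. The regular functions on the varieties of frames form a local system of commutative algebras $\cO$ on $M_g$, with an action of $G$. Matrix coefficients $y\otimes u\mapsto(\phi\mapsto\langle y,\phi u\rangle)$ identify
\[
\cO=\bigoplus_\lambda\V_\lambda\otimes V_\lambda .
\]
Let $\mathsf C$ denote the Weil operator, which acts by $i^{q-p}$ on type $(p,q)$. We call a frame \emph{unitary} if it is an isometry for the Hodge metric, or equivalently if $\phi(\jj u)=\mathsf C\,\overline{\phi(u)}$ for all $u$. We give $\cO$ the $L^2$-metric on the compact space of unitary frames. By Schur orthogonality the summands above are orthogonal, and each carries a constant multiple of the product of the Hodge metric and the metric of $V_\lambda$.

The Ceresa normal function is a section of a flat bundle of real tori. Its derivative is a closed real $1$-form $\vartheta$, with values in $\V_{111}\subset\bigwedge^3\V$, which represents the Johnson class. Normal functions are holomorphic and horizontal, so the $(1,0)$-part of $\vartheta$ has values of Hodge type $(1,2)$, and its $(0,1)$-part has values of type $(2,1)$.

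For $\xi\in\bigwedge^3V$, let $\vartheta(\xi)$ be the closed $\cO$-valued $1$-form $\phi\mapsto\langle\vartheta,\phi\xi\rangle$. Since $\vartheta$ is real and of total type $(2,2)$, we have
\begin{equation}\label{eq:real}
\vartheta(\jj\xi)=\mathsf C\,\overline{\vartheta(\xi)}\qquad\text{at every unitary frame.}
\end{equation}

\subsection{A quadratic relation}
Let $\cR=H^\bullet(M_g,\cO)$, and write $[\xi]\in\cR^1$ for the class of $\vartheta(\xi)$. Put
\[
N(\xi)=[\xi]\,[\jj\xi]\in\cR^2,\qquad\text{so that}\quad N(\jj\xi)=N(\xi).
\]
Let $\cT=\mathcal E^3$ be the set of ordered triples of basis vectors. We use a triple also to denote its exterior product. Put
\[
T=\sum_{\xi\in\cT}N(\xi),\qquad \sigma_i=\sum_{e\in\mathcal E}N(a_i,b_i,e).
\]
For a partition $\lambda$, set $\lambda(a_i)=\lambda_i$ and $\lambda(b_i)=-\lambda_i$. For $\xi=(e,e',e'')$, set $\lambda(\xi)=\lambda(e)+\lambda(e')+\lambda(e'')$. This is the scalar product of $\lambda$ with the weight of $\xi$.

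\begin{prop}\label{prop:relation}
The class $T$ is a nonzero multiple of $\kappa$, and
\[
\sum_{\xi\in\cT}\lambda(\xi)^2N(\xi)=\frac{3\|\lambda\|^2}{2g+1}\,T+6(g-1)\sum_{i=1}^g\lambda_i^2\sigma_i .
\]
\end{prop}

\begin{proof}
The Leray spectral sequence of $\pi$ degenerates, and the sections $\phi\mapsto\phi(u)$ trivialize $\cO\otimes\V$ as an $\cO$-module. So each $u\in V$ lifts to a unique class $\tilde u\in H^1(C_g,\cO)$ with $\pi_*(o\tilde u)=0$, and $H^\bullet(C_g,\cO)$ is free over $\cR$ on $1$, $o$, and the $\tilde e$ for $e\in\mathcal E$. We have $\pi_*(\tilde u\tilde v)=\langle u,v\rangle$. Writing the diagonal in dual bases, and using \eqref{eq:o}, we find
\begin{equation}\label{eq:diag}
\Delta_{12}=o_1+o_2+\gamma_{12},\qquad\gamma_{12}=\pm\sum_{e\in\mathcal E}\tilde e_1\,(\widetilde{\jj e})_2 .
\end{equation}
By Theorem~\ref{thm:hain} we have $\cR^1\cong V_{111}$. Schur's lemma then gives $\pi_*(\tilde u\tilde v\tilde w)=c_0[u\wedge v\wedge w]$ for a constant $c_0$. Hence $\pi^2_*(\gamma_{12}^3)=\pm c_0^2T$. On the other hand,
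\[
\gamma_{12}^3=\Delta_{12}(K_1^2+6K_1o_1+12o_1^2)-(o_1+o_2)^3,
\]
whose pushforward is $(1+3/m)\kappa\neq0$ by \eqref{eq:o}. This proves the first claim, and shows that $c_0\neq0$.

Now compute $\pi_*(\tilde u\tilde v\tilde w\tilde z)=\pi^2_*\big(\Delta_{12}\,(\tilde u\tilde v)_1(\tilde w\tilde z)_2\big)$ using \eqref{eq:diag}, and divide by $\pm c_0^2$. We obtain a bilinear map $\nu\colon V\times V\to\cR^2$ such that
\[
Q(u,v,w,z)=\langle u,v\rangle\nu(w,z)+\langle w,z\rangle\nu(u,v)+\sum_{e\in\mathcal E}[u\wedge v\wedge e]\,[w\wedge z\wedge\jj e]
\]
is alternating in its four arguments. Put $\sigma_{ik}=\sum_e[a_i\wedge b_i\wedge e]\,[a_k\wedge b_k\wedge\jj e]$. Then $\sigma_{ii}=\sigma_i$, and $\sum_k\sigma_{ik}=0$ because $\vartheta$ has primitive values. From $Q(a_i,b_i,a_i,b_i)=0$ we get $\nu(a_i,b_i)=-\sigma_i/2$.

Write $n(e,e')=\sum_{e''}N(e,e',e'')$. For $e\in\{a_i,b_i\}$ and $e'\in\{a_k,b_k\}$ with $i\neq k$, we have $e\wedge\jj e=a_i\wedge b_i$, so
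\[
n(e,e')=Q(e,e',\jj e,\jj e')=-Q(a_i,b_i,a_k,b_k)=\tfrac12(\sigma_i+\sigma_k)-\sigma_{ik}.
\]
Also $n(e,e)=0$ and $n(a_i,b_i)=n(b_i,a_i)=\sigma_i$. With $\sigma=\sum\sigma_i$, it follows that
\[
\sum_{e'}n(e,e')=(g+1)\sigma_i+\sigma\quad\text{for }e\in\{a_i,b_i\},\qquad
\sum_{e,e'}\lambda(e)\lambda(e')n(e,e')=-2\sum_i\lambda_i^2\sigma_i .
\]
In particular, $T=(4g+2)\sigma$. As $N$ is symmetric in the entries of a triple,
\begin{align*}
\sum_{\xi}\lambda(\xi)^2N(\xi)&=3\sum_{e,e'}\lambda(e)^2n(e,e')+6\sum_{e,e'}\lambda(e)\lambda(e')n(e,e')\\
&=6\|\lambda\|^2\sigma+6(g-1)\sum_i\lambda_i^2\sigma_i.\qedhere
\end{align*}
\end{proof}

\subsection{Hard Lefschetz}
The closed form $\omega_\vartheta=\sum_{\xi\in\cT}\vartheta(\xi)\wedge\vartheta(\jj\xi)$ is $G$-invariant, so it is an ordinary $2$-form on $M_g$. We may evaluate it at a unitary frame sending the $a_i$ to holomorphic differentials. There each $\vartheta(\xi)$ has type $(1,0)$ or $(0,1)$. By \eqref{eq:real}, $\omega_\vartheta$ is then a sum of forms $i\alpha\wedge\bar\alpha$, in which $\alpha$ and $\bar\alpha$ run through the coefficients of $\vartheta$ in an orthonormal basis. Thus $\omega_\vartheta$ is semipositive, and $\vartheta$ is bounded for any K\"ahler form $\omega\geq\omega_\vartheta$.

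The class of $\omega_\vartheta$ is $T$. It is a \emph{positive} multiple of $\kappa$, because $M_g$ contains a complete curve and $\kappa$ is ample. By Lemma~\ref{lem:metrics}, we can add to $\omega_\vartheta$ a complete K\"ahler form of class $T$. We fix the resulting form $\omega$, of class $2T$.

Let $\cH$ be the Hilbert space direct sum of the spaces $\cH^\bullet(\V_\lambda)\otimes V_\lambda$, formed with respect to $\omega$. Since $\vartheta(\xi)$ is bounded on the bundle of unitary frames,
\[
\J(\xi)x=\Pi(\vartheta(\xi)\wedge x)
\]
defines a bounded operator on $\cH$. By Lemma~\ref{lem:L2}(2), these operators anticommute with each other and commute with $L$. For $v\in H^\bullet_c(M_g,\cO)$ we have
\begin{equation}\label{eq:module}
\Pi([\xi]v)=\J(\xi)\Pi v,\qquad \Pi(2Tv)=L\,\Pi v .
\end{equation}

\begin{prop}\label{prop:HL}
Let $Z=\sum_{\xi\in\cT}h_\xi N(\xi)$ with all $h_\xi\geq2$. There is a constant $c>0$ such that $\|\Pi(Zv)\|\geq c\,\|\Pi v\|$ for all $j<d$ and all $v\in H^j_c(M_g,\cO)$.
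\end{prop}

\begin{proof}
On the exterior algebra of a Hermitian vector space, the adjoint of multiplication by a $1$-form $\alpha$ is $[(\mathsf C\bar\alpha)\wedge{},\Lambda]$. We apply this at each unitary frame, using \eqref{eq:real}. As $L$ and $\Lambda$ preserve $\cH$, we get $\J(\xi)^*=[\J(\jj\xi),\Lambda]$. So $L$ is K\"ahler in the sense of Section~\ref{sec:deform}, with $E=\bigwedge^3V$. Applying Proposition~\ref{prop:deform} to each of the vectors $\sqrt{h_\xi-2}\;\xi$ in turn shows that
\[
L_Z=L+\sum_{\xi\in\cT}(h_\xi-2)\J(\xi)\J(\jj\xi)
\]
is K\"ahler, and hence bounded below in degrees $j<d$. Finally, $\Pi(Zv)=L_Z\Pi v$ by \eqref{eq:module}.
\end{proof}

The constant $c$ depends on $Z$, but not on the summand of $\cO$ in which $v$ takes its values. This uniformity is what we use below.

\subsection{Proof of Theorem \ref{thm:johnson}}
Put $\epsilon=(2g+1)^{-1/2}$. In this subsection, implied constants depend only on $g$. Let $v_\lambda\in V_\lambda$ be a highest weight vector of norm one.

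\begin{lem}\label{lem:CG}
Let $u\in V_{111}$ be a unit vector of weight $\beta$, with $(\lambda,\beta)\leq-\epsilon\|\lambda\|$. The projection of $u\otimes v_\lambda$ to the sum of the isotypic components of $V_{111}\otimes V_\lambda$ whose highest weight has norm at least $\|\lambda\|$ has length $O(\|\lambda\|^{-1/2})$.
\end{lem}

\begin{proof}
The highest weights that occur have the form $\lambda+\beta'$, with $\beta'$ a weight of $V_{111}$. Let $p(\beta')$ be the squared length of the corresponding projection, so that $\sum p(\beta')=1$. If $p(\beta')\neq0$, then $\lambda+\beta$ is a weight of $V_{\lambda+\beta'}$. In that case $\beta'-\beta$ is a sum of positive roots, and $(\lambda,\beta'-\beta)\geq0$.

The Casimir element acts on $V_\mu$ by $(\mu,\mu+2\rho)$, where $\rho$ is half the sum of the positive roots. On $V_{\lambda+\beta'}$ this is $(\lambda,\lambda+2\rho)+2(\lambda,\beta')+O(1)$. Its expectation in the vector $u\otimes v_\lambda$ is $(\lambda,\lambda+2\rho)+2(\lambda,\beta)+O(1)$, since the cross terms involving root vectors change the weight of each factor. Comparing the two gives
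\[
\sum_{\beta'}p(\beta')\,(\lambda,\beta'-\beta)=O(1),
\]
where all terms are nonnegative. If $\|\lambda+\beta'\|\geq\|\lambda\|$, then $(\lambda,\beta')\geq-3/2$, so $(\lambda,\beta'-\beta)\geq\epsilon\|\lambda\|-3/2$. The lemma follows.
\end{proof}

\begin{prop}\label{prop:step}
Suppose that $\|\lambda\|$ is sufficiently large. Let $j<d$, and let $x\in H^j_c(M_g,\V_\lambda)$ satisfy $\Pi x\neq0$. Then $\Pi(\partial x)\neq0$ for some lowering Johnson map $\partial$.
\end{prop}

\begin{proof}
For $\lambda\neq0$, put
\[
\cT_\lambda=\{\xi\in\cT:|\lambda(\xi)|\geq\epsilon\|\lambda\|\},\qquad
Z_\lambda=\sum_{\xi\in\cT_\lambda}\frac{\lambda(\xi)^2}{\epsilon^2\|\lambda\|^2}N(\xi).
\]
By Proposition~\ref{prop:relation},
\[
Z_\lambda=3T-\sum_{\xi\notin\cT_\lambda}\frac{\lambda(\xi)^2}{\epsilon^2\|\lambda\|^2}N(\xi)+\frac{6(g-1)}{\epsilon^2\|\lambda\|^2}\sum_i\lambda_i^2\sigma_i .
\]
On the right each $N(\xi)$ has coefficient at least $2$, so Proposition~\ref{prop:HL} applies to $Z_\lambda$. There are finitely many possibilities for the set $\cT_\lambda$. For each of them we choose once and for all a partition $\lambda'$ realizing it, and we put $Z=Z_{\lambda'}$. Then $Z$ is a combination, with bounded coefficients, of the $N(\xi)$ with $\xi\in\cT_\lambda$. The class $v=x\otimes v_\lambda\in H^j_c(M_g,\cO)$ satisfies
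\begin{equation}\label{eq:lower}
\|\Pi(Zv)\|\geq c\,\|\Pi v\|>0,
\end{equation}
where $c$ depends only on $g$.

Suppose that $\Pi(\partial x)=0$ for all lowering Johnson maps $\partial$. Consider the $G$-equivariant map
\[
\Phi\colon V_{111}\otimes V_\lambda\to\cH^{j+1},\qquad u\otimes y\mapsto\J(u)\,\Pi(x\otimes y).
\]
Its norm is $O(\|\Pi v\|)$. A product of matrix coefficients is a matrix coefficient of the tensor product, so our assumption says that $\Phi$ vanishes on the $V_\mu$-isotypic component whenever $\|\mu\|<\|\lambda\|$. Moreover, $\J(\xi)$ depends only on the projection of $\xi$ to $V_{111}$. Lemma~\ref{lem:CG} therefore gives
\[
\|\J(\xi)\Pi v\|=O(\|\lambda\|^{-1/2})\,\|\Pi v\|\qquad\text{whenever }\lambda(\xi)\leq-\epsilon\|\lambda\|.
\]
If $\xi\in\cT_\lambda$, this estimate applies to one of $\xi$ and $\jj\xi$, as they have opposite weights. The operators $\J(\xi)$ and $\J(\jj\xi)$ anticommute and are bounded, so the same estimate holds for $\Pi(N(\xi)v)$. Summing, we get $\|\Pi(Zv)\|=O(\|\lambda\|^{-1/2})\|\Pi v\|$. This contradicts \eqref{eq:lower} when $\|\lambda\|$ is large.
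\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:johnson}]
If $x$ has nonzero image in $H^j(M_g,\V_\lambda)$, then $\Pi x\neq0$ by Lemma~\ref{lem:L2}(3). A Johnson map changes the norm of the highest weight by at most $\sqrt3$. So for $\|\lambda\|$ large we can apply Proposition~\ref{prop:step} a total of $d-j$ times. This gives a composite of lowering Johnson maps that does not kill $x$.
\end{proof}

\section{Local systems with many rows}
We turn to Theorem~\ref{thm:rows}. Here an exact identity on $C_g^n$ takes the place of the estimates above.

\subsection{Cuspidal classes}
Let $\pi_i\colon C_g^n\to C_g^{n-1}$ forget the $i$th point. We call $x\in H^\bullet_c(C_g^n)$ \emph{cuspidal} if it restricts to zero on every diagonal, and if $\pi_{i*}(K_i^rx)=0$ for all $i$ and all $r\geq0$.

\begin{prop}\label{prop:cusp}
Let $1\leq a\leq\min(g,n)$, and let $x\in H^\bullet_c(C_g^n)$ be cuspidal and invariant under permutations of the first $a$ points.
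\begin{enumerate}
\item If $c_1,\dots,c_n$ are nonzero rational numbers with sum zero, then $(\sum c_i^2K_i)^{g+1-a}x=0$.
\item If $a=g-1$, then $\kappa x=0$.
\end{enumerate}
\end{prop}

\begin{proof}
For a finite set $S$ and $c\in\Q^S$, put $\Theta(c)=-\sum_{s,t\in S}c_sc_t\gamma_{st}$ on $C_g^S$. If a class $\zeta$ of degree $2$ on a family of genus $g$ curves has fiber degree zero, then $(\pi_*\zeta^2)^{g+1}=0$ \cite{Mo,RW}. Let $0$ index the point of the universal curve over $C_g^S$. Taking $\zeta=\sum c_s\gamma_{s0}$ gives $\Theta(c)^{g+1}=0$.

Suppose that $S$ contains $\{1,\dots,n\}$. For $f\colon\{1,\dots,a\}\to S$, let $x_f$ be the pullback of $x$ to $C_g^S$ along $(p_{f(1)},\dots,p_{f(a)},p_{a+1},\dots,p_n)$. We claim that
\begin{equation}\label{eq:theta}
\Theta(c)^{g+1-a}\sum_fc_{f(1)}\cdots c_{f(a)}\,x_f=0.
\end{equation}
Add points $1',\dots,a'$ to $S$, with weights $y_1,\dots,y_a$. The coefficient of $y_1\cdots y_a$ in $\Theta(c,y)^{g+1}=0$ is a nonzero multiple of
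\[
\Theta(c)^{g+1-a}\prod_{i=1}^a\sum_{s\in S}c_s\gamma_{i's},
\]
plus terms containing a factor $\gamma_{i'k'}$. In every term, each primed index occurs exactly once. Multiply by the pullback of $x$ along $(p_{1'},\dots,p_{a'},p_{a+1},\dots,p_n)$, and integrate over the primed points. By cuspidality, a monomial contributes zero if it contains some $\Delta_{i'k'}$, or if some $i'$ lies on no diagonal in it. The remaining monomials give \eqref{eq:theta}.

For (1), take $S=\{1,\dots,n\}$. Then $x_f=0$ unless $f$ is a permutation of $\{1,\dots,a\}$, in which case $x_f=x$. As $\sum c_i=0$, we have $\Theta(c)=\sum c_i^2K_i-2\sum_{i<k}c_ic_k\Delta_{ik}$. The diagonals kill $x$, so (1) follows.

For (2), take $S=\{1,\dots,n,z\}$, with weight $1$ on the first $a$ points, weight $t$ on $z$, and weight $0$ elsewhere. Let $x^{(i)}$ be the pullback of $x$ with $p_z$ in the $i$th place. Put
\[
P=\sum_{i\leq a}o_i,\qquad \Xi=\sum_{i\leq a}\gamma_{iz},\qquad \eta=K+2o=2g\,o+\frac\kappa{2m}.
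\]
Then \eqref{eq:theta} reads
\[
(\Theta_0-2t\,\Xi+t^2\eta_z)^2\Big(x+t\sum_{i\leq a}x^{(i)}\Big)=0,
\]
where $\Theta_0$ is pulled back from $C_g^n$. We integrate over $z$. By \eqref{eq:o} we have $\pi_{z*}(\eta_z^2)=2g\kappa/m$ and $\pi_{z*}(\Xi\eta_z)=0$. By cuspidality, $\Xi\,x^{(i)}=(\Delta_{iz}-P-a\,o_z)x^{(i)}$, and a multiple of $x^{(i)}$ contributes only through its monomials containing $\Delta_{iz}$. The coefficients of $t^4$ and $t^3$ therefore give
\[
\Big(\frac{2g}m\kappa-4\sum_{i\leq a}\eta_i\Big)x=0,\qquad
\sum_{i\leq a}(K_i+2P+2a\,o_i)\,x=0.
\]
Using \eqref{eq:o} and $a=g-1=m/2$, these become $(\kappa-4gmP)x=0$ and $(\kappa+12mP)x=0$. Hence $\kappa x=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rows}}
Let $n=|\lambda|$. If $n\leq1$, the hypothesis forces $j<2g-2$, and then $H^j_c(M_g,\V_\lambda)=0$ by Harer's theorem. So assume that $n\geq2$, and put $a=\min(l(\lambda),g-1)$.

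By fact (i) of Section~\ref{sec:powers}, $H^j_c(M_g,\V_\lambda)$ is a direct summand of $H^{j+n}_c(C_g^n)^{S_a}$. This identification is compatible with multiplication by $\kappa$ and with the map to ordinary cohomology. The cuspidal classes in this summand form the kernel of a Galois equivariant map to a sum of Tate twists of $H^\bullet_c(C_g^{n-1})$. By fact (ii), it is enough to show that every cuspidal $x\in H^j_c(M_g,\V_\lambda)$ maps to zero in ordinary cohomology.

If $l(\lambda)\geq g-1$, then $\kappa x=0$ by Proposition~\ref{prop:cusp}(2). Give $M_g$ a complete K\"ahler form of class $\kappa$, using Lemma~\ref{lem:metrics}. Then $L\,\Pi x=0$, so $\Pi x=0$ because $j<d$.

Otherwise $a=l(\lambda)$, and the hypothesis says that $g+1-a\leq d-j$. Choose $c$ as in Proposition~\ref{prop:cusp}(1), and give $C_g^n$ a complete K\"ahler form of class $\sum c_i^2K_i$. Then $L^{g+1-a}\Pi x=0$. The class $x$ has degree $j+n$ and $C_g^n$ has dimension $d+n$, so again $\Pi x=0$, by Lemma~\ref{lem:L2}(1).

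In both cases Lemma~\ref{lem:L2}(3) finishes the proof. \qed

\end{document}
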